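\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem*{deft}{Definition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{rques}{\textbf{Remarks}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Var}{\operatorname{Var}}

\title{Global weak solutions of the Vlasov--Riesz system\\ beyond the Manev singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Vlasov equation with interaction potential $|x|^{\beta-d}$ and $\beta<1$, for which the force is less regular than the density. We construct global weak solutions for all bounded data of finite mass and energy, for $\beta>1/2$ in dimensions one and two (with either sign), and for $\beta>3d/(3d+4)$ in dimension $d\ge3$ (repulsive sign). As in Han-Kwan's work on the finite Larmor radius regime (\cite{HK}), the missing elliptic regularity is replaced by the regularity of moments taken in a single velocity direction. The main tool is an averaging lemma with optimal exponent: a force in $L^2_tH^{-\sigma}_x$, $0\le\sigma<1/4$, gives the moments almost $(1-\sigma)/3$ derivatives. For $\sigma=0$ the classical gain is $1/4$.
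\end{abstract}

\section{Introduction and main results}

\subsection{Physical motivation}

A collisionless gas whose particles interact through a power law is described by a Vlasov equation. In three dimensions, the potential $1/r$ gives the Vlasov--Poisson system, and $1/r^2$ is Manev's correction to Newtonian gravity (\cite{BDIV}). At the other end of the family is the Dirac potential, which appears in quasineutral plasmas (\cite{BN}). We are concerned with the potentials lying between those of Manev and Dirac. For them, a ripple in the density creates a force which grows as the wavelength decreases.

\subsubsection{The mathematical model}

Let $d\ge1$ and $0<\beta<1$. The Vlasov--Riesz system for the density $f(t,x,v)\ge0$, with $x,v\in\R^d$, is
\begin{equation}\label{VR}
\left\{\begin{array}{l}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\[2pt]
E=-\kappa\nabla_x(-\Delta_x)^{-\beta/2}\rho,\qquad \rho=\int f\,dv,\\[2pt]
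f_{|t=0}=f_0.
\end{array}\right.
\end{equation}
The interaction is repulsive if $\kappa=1$ and attractive if $\kappa=-1$. The Coulomb, Manev and Dirac potentials would correspond to $\beta=2$, $1$ and $0$. The energy is
$$\mathcal H(f)=\int|v|^2f\,dxdv+\kappa\|(-\Delta)^{-\beta/4}\rho\|_{L^2}^2 .$$

\subsubsection{Heuristic study}

The following computation explains the exponents. It is not used in the proofs.

Take a force of wavelength $1/K$ and amplitude $K^\sigma$. A particle of unit speed receives a kick $K^{\sigma-1}$ each time it crosses a wavelength. If the kicks add up like a random walk, its velocity changes in time $\tau$ by $\delta=K^{\sigma-1}(K\tau)^{1/2}$. The trajectory ceases to look straight at scale $1/K$ when $K\delta\tau=1$, that is for $\delta=K^{-2(1-\sigma)/3}$. This is Dupree's resonance broadening (\cite{Du}).

Phase mixing leaves in the density only the contribution of a band of velocities of width $\delta$. We therefore expect a fluctuation of size $\delta^{1/2}=K^{-(1-\sigma)/3}$. If this fluctuation creates the force, then $\sigma=1-3\beta/2$. The product of the force and a moment is small at high frequency when $\sigma<1/4$, which means $\beta>1/2$.

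\subsection{Existing results}

\subsubsection{State of the art about the Vlasov--Riesz system}

\begin{enumerate}
\item \underline{The case $\beta>1$.} The force is more regular than the density, and its compactness gives global weak solutions. This is the method of Arsenev (\cite{Ar}) and of Horst and Hunze (\cite{HH}).

\item \underline{The case $\beta=1$.} The force is a Riesz transform of $\rho$, so the conservation laws still bound it in a Lebesgue space. Global weak solutions were constructed by Dietz for the flat Vlasov--Poisson system (\cite{Di}), and by Choi and Jeong for the Vlasov--Manev--Fokker--Planck system and related ones (\cite{CJ1}).

\item \underline{The case $\beta<1$.} Smooth solutions exist for a short time: see Choi and Jeong (\cite{CJ2}) for a range of $\beta$ in the whole space, and Chaub (\cite{Ch}) on the torus. For $\beta=0$ the problem is ill-posed in Sobolev spaces (\cite{BN}, \cite{HKN}).
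\end{enumerate}
To our knowledge, global existence for large data was not known for any $\beta<1$. The conservation laws bound $E$ only in spaces of negative order, while $f$ is merely bounded. They do not even give a meaning to the product $Ef$.

\subsubsection{State of the art about averaging with a force}

Moments of solutions of free transport gain half a derivative (Golse, Lions, Perthame and Sentis, \cite{GLPS}). This persists for smooth forces (Berthelin and Junca, \cite{BJ}). For $E\in L^2$ and $f\in L^\infty$, DiPerna and Lions (\cite{DL}) treat $\operatorname{div}_v(Ef)$ as a source and gain $1/4$ of a derivative. The commutator method of Jabin, Lin and Tadmor (\cite{JLT}) gives the same exponent. These results do not apply when the force is only bounded as a distribution.

Our starting point is the paper \cite{HK} of Han-Kwan, where the Poisson equation gives no regularity along the magnetic field. He averages in the parallel velocity alone, measures the resulting partial moments in a weak norm in the other variables, and pairs them with the field in dual Sobolev spaces. We use the same device. There is no magnetic field here, and the parallel direction is chosen according to the frequency under study.

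\subsection{Notations and a definition}

We fix $T>0$ and write $I=[0,T]$, $z=(x,v)$, $\langle v\rangle=(1+|v|^2)^{1/2}$. The symbols $\|\cdot\|$ and $\|\cdot\|_1$ denote the $L^2$ and $L^1$ norms in all the variables of a function, including $t\in I$.

The frequencies $K$ and $\mu$ run over $1,2,4,\dots$ Let $P_{\le K}$ be the Fourier multiplier in $x$ with symbol $\chi(k/K)$, where $0\le\chi\le1$ is smooth and radial, $\chi=1$ for $|k|\le1$ and $\chi=0$ for $|k|\ge2$. We set $P_1=P_{\le1}$ and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$. The spectrum of a function is the support of its Fourier transform in $x$. Constants in $\lesssim$ may depend on $d$, $T$ and the exponents.

\begin{deft}
A non-negative, weakly continuous $f\in L^\infty(\R_+;L^1\cap L^\infty(\R^{2d}))$ is a global weak solution of \eqref{VR} if for each $T$ there is $\sigma\ge0$ such that
$$E\in L^2(I;H^{-\sigma})+L^1(I\times\R^d),$$
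and if for every $\Phi\in C_c^\infty([0,T)\times\R^{2d})$ one has $\int f\Phi\,dv\in L^2(I;H^\sigma)$ and
\begin{equation}\label{weak}
\int f(\partial_t\Phi+v\cdot\nabla_x\Phi)\,dtdz+\Big\langle E,\int f\nabla_v\Phi\,dv\Big\rangle+\int f_0\Phi_{|t=0}\,dz=0 .
\end{equation}
\end{deft}

The moments are also bounded, so the bracket is defined by duality. It is the limit of the integrals obtained by mollifying $E$ in $x$, hence it does not depend on the decomposition of $E$. For $\sigma=0$ this is the usual notion of solution in the sense of distributions.

\subsection{Statement of the results}

Set
$$\beta_d=\begin{cases}\frac12&d\le2,\\[2pt] \frac{3d}{3d+4}&d\ge3,\end{cases}
\qquad\qquad
\sigma_d(\beta)=\begin{cases}1-\frac{3\beta}2&d\le2,\\[2pt] \frac{(3d+4)(1-\beta)-2}{8}&d\ge3.\end{cases}$$
Note that $\sigma_d(\beta)<1/4$ exactly when $\beta>\beta_d$.

\begin{thm}\label{main}
Let $\beta_d<\beta<1$. Let $\kappa=\pm1$ if $d\le2$ and $\kappa=1$ if $d\ge3$. Let $f_0\ge0$ belong to $L^1\cap L^\infty(\R^{2d})$ and have finite kinetic and potential energy. Then \eqref{VR} has a global weak solution. It conserves mass and satisfies $\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}$ and $\mathcal H(f(t))\le\mathcal H(f_0)$.

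The definition holds with every $\sigma\in[0,1/4)$ such that $\sigma>\sigma_d(\beta)$. If $d\le2$, the $L^1$ part of $E$ can be taken to be zero.
\end{thm}

The proof rests on an a priori estimate for the linear equation. Here is its simplest form.

\begin{thm}\label{avg}
Let $0\le\sigma<1/4$, $C_0>0$ and $\psi\in C_c^1(\R^d)$. Consider all forces $E\in L^\infty(I;W^{1,\infty})$ with $\|E\|_{L^2(I;H^{-\sigma})}\le C_0$, and all solutions of $\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0$ with compactly supported data $0\le f_0\le1$ of mass at most $1$. Let $\rho_\psi=\int f\psi\,dv$.
\begin{enumerate}
\item[(i)] If $s<(1-\sigma)/3$, these moments $\rho_\psi$ form a bounded subset of $L^2(I;H^s)$.
\item[(ii)] If $s>(1-\sigma)/3$ and $\psi=1$ on the unit ball, they do not.
\end{enumerate}
\end{thm}

\begin{rques}
\begin{enumerate}
\item In three dimensions, Theorem \ref{main} covers the repulsive potentials $|x|^{-a}$ with $2<a<30/13$.
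\item One can take $\sigma=0$ when $\beta>2/3$ and $d\le2$, or when $\beta>\frac{3d+2}{3d+4}$ and $d\ge3$. The force is then a function, although it need not be one at $t=0$.
\item Besides \cite{HK}, the proof borrows three ideas. Averaging estimates are derived from a positive commutator, as in \cite{JLT} and in the energy method of Ars\'enio and Lerner (\cite{AL}). The oscillations of the force are integrated along trajectories, as by Champagnat and Jabin (\cite{CJa}). Our stopping times are the greedy partitions used for functions of bounded $p$-variation (see Koch and Tataru, \cite{KT}).
\end{enumerate}
\end{rques}

\section{A priori estimates for the regularized system}

From now on $\gamma=1-\beta$ is the number of derivatives lost by the force.

\subsection{$L^p$ norms and energy}

For dyadic $n$, let $\mathcal K_n=-\kappa\nabla(-\Delta)^{-\beta/2}P_{\le n}$. This is a convolution with a bounded Lipschitz kernel. Hence the Vlasov equation with force $E_n=\mathcal K_n\rho_n$ and datum $f_0\mathbf 1_{|z|\le n}$ has a unique global solution $f_n$, transported by a measure preserving flow (\cite{Do}). It conserves all $L^p$ norms, as well as the energy
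$$\int|v|^2f_n\,dz+\kappa\int\rho_n(-\Delta)^{-\beta/2}P_{\le n}\rho_n\,dx .$$
At $t=0$ this energy tends to $\mathcal H(f_0)$, by dominated convergence.

\begin{lem}\label{energy}
Under the assumptions of Theorem \ref{main}, $\int\langle v\rangle^2f_n\,dz$ and $\|\rho_n(t)\|_{L^{1+2/d}}$ are bounded uniformly in $n$ and $t$.
\end{lem}

\begin{proof}
Let $e=\int|v|^2f_n\,dz$. Optimizing $\rho_n\le Cr^d+r^{-2}\int|v|^2f_n\,dv$ in $r$ gives $\|\rho_n\|_{L^{1+2/d}}\le Ce^{d/(d+2)}$. If $\kappa=1$, the energy bounds $e$. If $\kappa=-1$ and $d\le2$, the Hardy--Littlewood--Sobolev inequality and interpolation with $L^1$ bound the potential energy by $C\|\rho_n\|^2_{L^{2d/(d+\beta)}}\le Ce^{(d-\beta)/2}$. This exponent is less than $1$.
\end{proof}

\subsection{First bounds on the force field}

Uniformly in $n$, we have
\begin{equation}\label{mult}
\|\mathcal K_nP_K\|_{L^p\to L^p}\lesssim K^\gamma\quad(p=1,2),\qquad\|P_K\|_{L^1\to L^2}\lesssim K^{d/2}.
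\end{equation}
For $K\ge2$ this is scaling. For $K=1$, decompose the symbol of $\mathcal K_nP_1$ dyadically near $k=0$ and use $\gamma>0$. These bounds control the low frequencies of $E_n$. The next section deals with the high ones.

\section{Proof of Theorems \ref{main} and \ref{avg} (i)}

The first three steps concern the linear equation. The coupling enters in Step 4.

\subsection*{\underline{Step 1}: Partial moments for a force with bounded spectrum}

\begin{prop}\label{band}
Let $K\ge2$, $1\le N\le K$ and $0<m\le1$. Let $F\in L^2(I\times\R^d)$ have spectrum in $\{|k|\le K\}$. Let $g,S_0,S_1\in L^1(I\times\R^{2d})$ be supported in a compact subset of $\{|v|\le1\}$, with $|g|\le1$, $\int|g(t)|\,dz\le m$ and
\begin{equation}\label{eqg}
\partial_tg+v\cdot\nabla_xg+F\cdot\nabla_vg=S_0+\operatorname{div}_xS_1 .
\end{equation}
Then, for all $\epsilon>0$ and $\mu\le K$,
$$\mu\Big\|P_\mu\int g\,dv\Big\|^2\lesssim K^\epsilon H,\qquad
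H:=mN+\|S_0\|_1+K\|S_1\|_1+N^{-2}\|F\|^2_{L^2H^{1/2}}.$$
\end{prop}

We shall differentiate in time a quadratic functional of $g$. In the result, the force is paired with the moment of a quadratic expression in $g$, and this moment is regular as well. To use this, we estimate a whole family of multilinear expressions at once. They are indexed by trees.

\begin{proof}
\textbf{Kernels.} Given $j\in\{1,\dots,d\}$, write $w=(w_\parallel,w_\perp)$ with $w_\parallel=w_j$. If $d=1$ there is no $w_\perp$. A \emph{profile} is an index $j$ together with a real function $A(y,w_\perp)$ on $\R^d\times\R^{d-1}$ whose Fourier transform is in $C_c^\infty(\{k_j\ne0\})$, where $k$ is dual to $y$. Profiles are stable under differentiation and under multiplication by polynomials. For $\lambda\in[N,K]$ set
$$\delta=N/\lambda,\qquad A_\lambda(y,w_\perp)=\lambda^d\delta^{1-d}A(\lambda y,w_\perp/\delta).$$
A \emph{kernel} of frequency $\lambda$ is a function
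$$b(y,w)=A_\lambda(y,w_\perp)\,\delta^{-1}h(w_\parallel/\delta),$$
where $h$ is $h_0(u)=u/(1+u^2)$ or one of its derivatives. We have $|h(u)|\lesssim\langle u\rangle^{-1}$ and $uh(u)=c_h+O(\langle u\rangle^{-1})$, with $c_{h_0}=1$ and $c_h=0$ otherwise. Since $\lambda\delta=N$ and $\delta\ge1/K$, it follows that
\begin{gather}
\int_{|w|\le2}\big(|b|+K^{-1}|\nabla_yb|\big)\,dydw\lesssim\log K,\label{b1}\\
w\cdot\nabla_yb=c_h\lambda\,(\partial_{y_j}A)_\lambda(y,w_\perp)+r,\qquad\int_{|w|\le2}|r|\,dydw\lesssim N\log K.\label{b2}
\end{gather}
Moreover, for each multi-index $\alpha$, the components of $(\lambda y)^\alpha\delta\nabla_wb$ are kernels of frequency $\lambda$.

\medskip\noindent\textbf{Trees.} Let $\cT$ be a tree with vertices $1,\dots,n$, rooted at $1$. Each edge $e=(i,i')$ carries a kernel $b_e$, with its own direction and frequency. The \emph{shape} of $\cT$ consists of all these data except the frequencies. Define
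$$g_\cT(t,z_1)=\int\prod_{i=1}^ng(t,z_i)\prod_{e=(i,i')}b_e(z_i-z_{i'})\,dz_2\cdots dz_n .$$
Integrating the leaves one after the other and using \eqref{b1}, we get
\begin{equation}\label{leaf}
|g_\cT|\lesssim(\log K)^{n-1}|g| .
\end{equation}
Constants may now depend on the shapes and profiles. We introduce the partial and full moments
$$\eta_\cT(t,x,v_\perp)=\int g_\cT\,dv_\parallel,\qquad\rho_\cT(t,x)=\int g_\cT\,dv .$$
In $A_\lambda*\eta_\cT$, the convolution is in $(x,v_\perp)$ and the parallel direction is that of $A$.

Let $\theta_n$ be the infimum of the $\theta>0$ with the following property: for each shape with $n$ vertices and each profile $A$, there is $C$ such that
\begin{equation}\label{theta}
\lambda^{1/2}\|A_\lambda*\eta_\cT\|\le CK^\theta H^{1/2}
\end{equation}
for all data as in the proposition and all choices of frequencies in $[N,K]$. By \eqref{leaf} and $m\le H$, we have $0\le\theta_n\le1/2$. We also set $\theta_0=0$.

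\medskip\noindent\textbf{From partial to full moments.} Let $\theta>\theta_n$, and let $p\in C_c^\infty(\R^d\setminus\{0\})$ be real and even. We claim that
\begin{equation}\label{full}
\|\rho_\cT\|+\mu^{1/2}\|p(D/\mu)\rho_\cT\|\lesssim K^\theta H^{1/2}\qquad(\mu\le K).
\end{equation}
The bound on the first term, and on the second if $\mu\le N$, follows from \eqref{leaf} and $mN\le H$.

Let $\mu>N$ and $\delta=N/\mu$. By a partition of unity, we may assume that $p$ is supported in some set $\{k_j\neq0\}$. Take $A=\check p(y)a(w_\perp)$, where $a$ is real and even, $\int a=1$ and $\hat a\in C_c^\infty$. Let $\zeta\in C_c^\infty(\R^{d-1})$ equal $1$ on the unit ball. The mollification of $\zeta$ by $a$ at scale $\delta$ is $1+O(\delta)$ on that ball. Therefore
$$\Big\|p(D/\mu)\rho_\cT-\int\zeta\,(A_\mu*\eta_\cT)\,dv_\perp\Big\|\lesssim\delta\|g_\cT\| .$$
Since $\mu\delta^2m\le H$, the claim follows from \eqref{leaf} and \eqref{theta}. It now suffices to prove $\theta_1=0$.

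\medskip\noindent\textbf{A convexity inequality.} We show that
\begin{equation}\label{convex}
2\theta_n\le\max_{0\le l<n}(\theta_l+\theta_{2n-l})\qquad(n\ge1).
\end{equation}
Fix $\cT$, $A$, $\lambda$ as in \eqref{theta}, and $\nu>0$. Let $B$ be the profile with $\hat B=|\hat A|^2/(ik_j)$. Join the roots of two copies of $\cT$ by a central edge, with kernel $B_\lambda\,\delta^{-1}h_0(w_\parallel/\delta)$. Call the resulting tree $\cT'$ and put $Q(t)=\int g_{\cT'}(t,z)\,dz$. By \eqref{leaf}, $|Q|\lesssim K^\nu H$.

The kernels are smooth and $g$ has compact support. So $Q$ is absolutely continuous, and $Q'$ is given by \eqref{eqg} and the Leibniz rule (mollify $g$ in $z$ to justify this). On the kernel of an edge $(i,i')$, the operator $\sum_i(v_i\cdot\nabla_{x_i}+F(t,x_i)\cdot\nabla_{v_i})$ gives
$$w\cdot\nabla_yb_e+\big(F(t,x_i)-F(t,x_{i'})\big)\cdot\nabla_wb_e,\qquad(y,w)=z_i-z_{i'} .$$
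Thus $Q(T)-Q(0)$ is a finite sum of terms of three kinds.

\begin{itemize}
\item \emph{Source terms.} One vertex carries $S_0$ instead of $g$, or it carries $S_1$ and an adjacent kernel is differentiated in $y$. Take this vertex as the root and integrate the leaves. By \eqref{b1} these terms are $O(K^\nu H)$.

\item \emph{Transport terms.} We use \eqref{b2}. The remainders $r$ contribute $O(K^\nu mN)$. The main part of \eqref{b2} does not depend on $w_\parallel$. If removing the edge $e$ leaves the trees $\cT_1$ and $\cT_2$, rooted at the ends of $e$, this part contributes
$$c_{h_e}\lambda_e\int\eta_{\cT_1}\,\big((\partial_{y_{j_e}}A_e)_{\lambda_e}*\eta_{\cT_2}\big)\,dtdxdv_\perp .$$
For the central edge this is exactly $\lambda\|A_\lambda*\eta_\cT\|^2$. For any other edge, the two trees have $l$ and $2n-l$ vertices, with $1\le l<n$. The integral is unchanged if $\eta_{\cT_1}$ is convolved with $\tilde A_{\lambda_e}$, where $\tilde A$ is a profile whose Fourier transform is $1$ on the support of $\hat A_e$. By \eqref{theta} the term is $O(K^{\theta_l+\theta_{2n-l}+2\nu}H)$.

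\item \emph{Force terms.} Write $F=\sum_{\mu\le K}F_\mu$ with $F_\mu=P_\mu F$. Then $\|\partial^\alpha F_\mu\|\lesssim\mu^{|\alpha|-1/2}NH^{1/2}$. By \eqref{full}, every tree $\mathcal S$ with $2n$ vertices satisfies
\begin{equation}\label{pair}
\Big|\int\partial^\alpha F_\mu\,\rho_{\mathcal S}\,dtdx\Big|\lesssim\mu^{|\alpha|-1}NK^{\theta_{2n}+\nu}H .
\end{equation}
Recall that the components of $\nabla_wb_e$ are kernels multiplied by $\lambda_e/N$.

If $\mu>K^{-\nu}\lambda_e$, treat $F_\mu(t,x_i)$ and $F_\mu(t,x_{i'})$ separately, with the root at $i$ or at $i'$. By \eqref{pair} with $\alpha=0$, the contribution is $O(K^{\theta_{2n}+2\nu}H)$.

If $\mu\le K^{-\nu}\lambda_e$, fix an integer $L\ge(1+d/2)/\nu$ and expand:
$$F_\mu(t,x_i)-F_\mu(t,x_i-y)=-\sum_{1\le|\alpha|<L}\frac{(-y)^\alpha}{\alpha!}\partial^\alpha F_\mu(t,x_i)+O\big(|y|^L\mu^{L+d/2}\|F(t)\|_{L^2}\big).$$
The term of index $\alpha$ gives integrals of the form \eqref{pair}, multiplied by $\lambda_e^{1-|\alpha|}/N$. It is therefore $O(K^{\theta_{2n}+\nu}H)$. Integrating the leaves, we bound the contribution of the remainder by
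$$CK^\nu\,\frac{\lambda_e}N\,K^{d/2-\nu L}\|F\|\,m\lesssim K^\nu H,$$
because $m\le m^{1/2}\le H^{1/2}$. There are $O(\log K)$ values of $\mu$.
\end{itemize}

For a given $\nu$ only finitely many shapes occur. We conclude that
$$\lambda\|A_\lambda*\eta_\cT\|^2\lesssim K^{3\nu}H\max_{0\le l<n}K^{\theta_l+\theta_{2n-l}},$$
which proves \eqref{convex}.

\medskip\noindent\textbf{Conclusion.} Let $\nu>0$. As $(\theta_n)$ is bounded, the sequence $\theta_n-\nu n$, $n\ge0$, has a maximum. Let $n$ be the first index where it is attained. If $n\ge1$, then $\theta_l+\theta_{2n-l}<2\theta_n$ for all $l<n$, which contradicts \eqref{convex}. Hence $n=0$ and $\theta_1\le\nu$. Since $\nu$ is arbitrary, $\theta_1=0$.
\end{proof}

\begin{coro}\label{scaled}
Let $R\ge1$. In Proposition \ref{band}, allow supports in $\{|v|\le5R\}$, a spectrum in $\{|k|\le2K\}$, $1\le N\le KR$ and $|g|\lesssim1$. Then
$$K\Big\|P_K\int g\,dv\Big\|^2\lesssim(KR)^\epsilon R^{d-1}\Big(mN+\|S_0\|_1+K\|S_1\|_1+R^{d-1}N^{-2}\|F\|^2_{L^2H^{1/2}}\Big).$$
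\end{coro}

\begin{proof}
Let $R'\in[5R,10R)$ be dyadic. Apply the proposition to a constant multiple of $g(t,R'x,R'v)$, whose force is $F(t,R'x)/R'$, with $2KR'$ in place of $K$ and $\mu=KR'$. Up to constants, the left-hand side is multiplied by $R^{1-3d}$, the first three terms of $H$ by $R^{-2d}$, and the last one by at most $R^{-1-d}$.
\end{proof}

\subsection*{\underline{Step 2}: Filtering the high frequencies of the force}

In Steps 2 and 3 we fix $0\le\sigma<1/4$ and a force $E=E^\sharp+E^\flat$ such that
\begin{equation}\label{force}
\|P_KE^\sharp\|\le\cE K^\sigma\quad\text{for all }K,\qquad\|E^\flat\|_1\le\cL .
\end{equation}
We assume that both parts are in $L^\infty(I;W^{1,\infty})$ and that $E^\sharp$ has bounded spectrum. No constant will depend on these two assumptions. Let $Z_t(z)=(X,V)(t,z)$ be the flow of $E$.

For $R\ge1$ and $0<m\le1$, let $\cW(R,m)$ be the set of measurable \emph{weights} $\xi(t,z)$, right-continuous in $t$ and compactly supported in $z$, such that
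$$|\xi|\le\mathbf 1_{|V|\le R},\qquad\sup_t\int|\xi|\,dz\le m,\qquad\Var\xi:=\int\Var_{[0,T)}\xi(\cdot,z)\,dz<\infty .$$
Here $\Var_{[0,T)}$ is the total variation in time. Vector weights are treated component by component. The density of a weight is
$$\rho[\xi](t,x)=\int\xi\big(t,Z_t^{-1}(x,v)\big)\,dv .$$
It satisfies $\int G\rho[\xi]\,dx=\int G(t,X)\xi\,dz$ for any bounded $G(t,x)$, and
\begin{equation}\label{triv}
|\rho[\xi]|\lesssim R^d,\qquad\|\rho[\xi]\|^2\lesssim R^dm,\qquad\|P_1\rho[\xi]\|^2\lesssim m .
\end{equation}

The next lemma straightens the primitive of a field along a trajectory. It expresses the cost of this operation through the density of another weight of the same class.

\begin{lem}\label{stop}
Let $G\in L^\infty(I;W^{1,\infty})$ be a vector field, $\delta>0$ and $\xi\in\cW(R,m)$. Put $W(t,z)=\int_0^tG(s,X(s,z))\,ds$. There are a function $\bar W$, Lipschitz in $t$, with $|W-\bar W|\le2\delta$, and a vector weight $\xi^*\in\cW(R,m)$, such that the finite number
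$$J=\delta^{-1}\int|\xi|\,|\partial_t\bar W|\,dtdz$$
satisfies
\begin{equation}\label{J}
\Var\xi^*\le2\Var\xi+2J,\qquad J\le2\Var\xi+\delta^{-1}\Big|\int G\cdot\rho[\xi^*]\,dtdx\Big| .
\end{equation}
\end{lem}

\begin{proof}
Fix $z$. Let $t_0=0$, and let $t_{i+1}$ be the first time in $(t_i,T]$ at which $|W-W(t_i)|=\delta$, if there is one. These times are measurable in $z$, and their number is bounded since $G$ is bounded. Let $\bar W$ be the piecewise affine interpolant of $W$ at these times, constant after the last one. Then $|W-\bar W|\le2\delta$.

On $I_i=[t_i,t_{i+1})$ put $\xi^*=|\xi|e_i$, where $e_i=(W(t_{i+1})-W(t_i))/\delta$ is a unit vector. After the last time put $\xi^*=0$.

Since $|\partial_t\bar W|=\delta/|I_i|$ on $I_i$, the number $J$ is the integral in $z$ of the sum of the means of $|\xi|$ over the $I_i$. The values of $|\xi|$ at the two ends of $I_i$ add up to at most twice its mean plus its variation on $I_i$. This gives the first inequality. Next,
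$$\delta J=\int\xi^*\cdot\partial_t\bar W\,dtdz=\int G\cdot\rho[\xi^*]\,dtdx-\int\xi^*\cdot\partial_t(W-\bar W)\,dtdz .$$
The function $W-\bar W$ vanishes at both ends of each $I_i$. An integration by parts on each $I_i$ bounds the last integral by $2\delta\Var\xi$.
\end{proof}

\begin{prop}\label{lag}
Let $\xi\in\cW(R,m)$, $\epsilon>0$, and
$$\Psi(K)=m+\big(KmR^d\cL\big)^{1/2}+\big(K^{1+2\sigma}m^2R^{d-1}\cE^2\big)^{1/3}.$$
Then, with constants depending only on $d,T,\sigma,\epsilon$,
\begin{align}
K\|P_K\rho[\xi]\|^2&\lesssim(KR)^\epsilon R^{d-1}\big(\Var\xi+\Psi(K)\big)\quad\text{for all }K,\label{B1}\\
\Big|\int E\,\rho[\xi]\,dtdx\Big|&\lesssim R^d\cL+R^{\epsilon+(d-1)/2}\cE\big(\Var\xi+\Psi(1)\big)^{1/2}.\label{B2}
\end{align}
\end{prop}

\begin{proof}
It is enough to prove these bounds with $2\epsilon$ in place of $\epsilon$, and when $\sigma+\epsilon/2<1/4$. Write $a=R^{d-1}\cE^2$, $\ell=R^d\cL$ and
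$$\Psi_\epsilon(K)=m+(Km\ell)^{1/2}+\big((KR)^\epsilon K^{1+2\sigma}m^2a\big)^{1/3}.$$
This function is non-decreasing, and $\Psi_\epsilon(\mu)\le(\mu/K)^{1/2}\Psi_\epsilon(K)$ for $\mu\ge K$.

Take any $K_*$ so large that $P_\mu E^\sharp=0$ for $\mu\ge K_*$. Let $\Theta$ be the best constant such that
$$K\|P_K\rho[\xi]\|^2\le\Theta\,(KR)^\epsilon R^{d-1}\big(\Var\xi+\Psi_\epsilon(K)\big)$$
for all $K\le K_*$ and all $\xi\in\cW(R,m)$. It is finite by \eqref{triv}. The function $P_\mu E^\sharp$ only sees the blocks $\mu/2$, $\mu$, $2\mu$ of a density. Summing a geometric series of ratio $2^{\sigma+\epsilon/2-1/4}$, we obtain for all $\xi\in\cW(R,m)$
\begin{equation}\label{tail}
\sum_{\mu\ge K}\Big|\int P_\mu E^\sharp\,\rho[\xi]\,dtdx\Big|\lesssim\big(\Theta a(KR)^\epsilon K^{2\sigma-1}\big)^{1/2}\big(\Var\xi+\Psi_\epsilon(K)\big)^{1/2}.
\end{equation}
Also $|\int E^\flat\rho[\xi]|\lesssim\ell$. Both claims therefore follow if we prove $\Theta\lesssim1$.

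Fix $\xi$, $K\le K_*$ and a number $M\ge1$ to be chosen. The constants below do not depend on $M$. Write $\Psi_\epsilon=\Psi_\epsilon(K)$ and set $\delta=M\Psi_\epsilon/(mK)$. Then
\begin{equation}\label{delta}
K\delta\ge1,\qquad mK\delta=M\Psi_\epsilon,\qquad\ell/\delta\le\Psi_\epsilon,\qquad a(KR)^\epsilon K^{2\sigma-1}\delta^{-2}\le M^{-2}\Psi_\epsilon .
\end{equation}
We are going to show that
\begin{equation}\label{absorb}
K\|P_K\rho[\xi]\|^2\lesssim(M+\Theta M^{-2})(KR)^\epsilon R^{d-1}(\Var\xi+\Psi_\epsilon).
\end{equation}
If $K=1$ or $\delta>R$, this follows from \eqref{triv}. Assume $K\ge2$ and $\delta\le R$.

Let $F=P_{\le K}E^\sharp$, and apply Lemma \ref{stop} to $G=E-F$. By \eqref{J}, \eqref{tail} and \eqref{delta},
$$J\lesssim\Var\xi+\Psi_\epsilon+(\Theta M^{-2}\Psi_\epsilon)^{1/2}(\Var\xi+J+\Psi_\epsilon)^{1/2}.$$
Since $J$ is finite, Young's inequality gives
\begin{equation}\label{Jb}
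J\lesssim\Var\xi+(1+\Theta M^{-2})\Psi_\epsilon .
\end{equation}

We now introduce the filtered velocity $\tilde V=V-W+\bar W$. It satisfies
$$|\tilde V-V|\le2\delta,\qquad\partial_t\tilde V=F(t,X)+\partial_t\bar W .$$
Let $\tilde\xi$ be a mollification of $\xi$ in time, after extension by its limits at the ends of $I$. We take the mollification scale so small that $\tilde\xi=0$ for $|V|>2R$. Let $\omega$ be a smooth probability density supported in the unit ball, and define $g$ by
$$\int g(t,z)\Phi(z)\,dz=\int\tilde\xi(t,z)\,\Phi(X,\tilde V+\delta u)\,\omega(u)\,dudz .$$
As the flow preserves the measure, $g(t,x,v)$ is the integral in $v'$ of $\tilde\xi\,\delta^{-d}\omega((v-\tilde V)/\delta)$, evaluated at $Z_t^{-1}(x,v')$. Only $|v'-v|\le3\delta$ contributes. Hence
$$|g|\lesssim\mathbf 1_{|v|\le5R},\qquad\int|g|\,dz\le m,\qquad\int g\,dv=\rho[\tilde\xi].$$
Differentiating the definition of $g$ in time gives \eqref{eqg}, with three sources, all supported in $\{|v|\le5R\}$.
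\begin{itemize}
\item The difference between $\partial_tX=V$ and $\tilde V+\delta u$ gives $S_1$, with $\|S_1\|_1\le3\delta mT$.
\item The derivative $\partial_t\tilde\xi$ gives a part of $S_0$ of norm at most $\Var\xi$.
\item The term $\partial_t\bar W\cdot\nabla_v\Phi$, integrated by parts in $u$, gives the rest of $S_0$. Its norm is at most $C\delta^{-1}\int|\tilde\xi||\partial_t\bar W|$.
\end{itemize}
Apply Corollary \ref{scaled} with $N=K\delta$, use $\|F\|^2_{L^2H^{1/2}}\lesssim\cE^2K^{1+2\sigma}$, and let $\tilde\xi$ tend to $\xi$. We find
$$K\|P_K\rho[\xi]\|^2\lesssim(KR)^\epsilon R^{d-1}\big(mK\delta+\Var\xi+J+aK^{2\sigma-1}\delta^{-2}\big).$$
With \eqref{delta} and \eqref{Jb}, this is \eqref{absorb}. Thus $\Theta\le C(M+\Theta M^{-2})$, and we choose $M^2\ge2C$.
\end{proof}

\subsection*{\underline{Step 3}: Regularity of the velocity moments}

Let $f$ be the solution with force $E$ and compactly supported datum $0\le f_0\le1$ of mass at most $1$. We have no uniform bound on the variation of $t\mapsto V(t,z)$. So we cannot localize in velocity by an ordinary cut-off, and we use stopping times again.

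\begin{lem}\label{shell}
For $R=1,2,4,\dots$, let $m_R\in(0,1]$ be an upper bound for $\sup_t\int_{\langle v\rangle\ge R/2}f\,dz$. There are non-negative weights $\xi_R\in\cW(3R,m_R)$, vanishing for $\langle V\rangle<R/2$, such that $\sum_R\xi_R=f_0$ and
\begin{equation}\label{varR}
\Var\xi_R\lesssim R^{d-1}\cL+R^{d-3+\epsilon}\cE^2+\Psi(1).
\end{equation}
Here $\Psi$ is formed with $R$ and $m_R$.
\end{lem}

\begin{proof}
Let $s_0=0$, and let $s_{i+1}$ be the first time in $(s_i,T]$ at which $|V-V(s_i)|=\langle V(s_i)\rangle/2$. This splits $[0,T)$ into a bounded number of complete intervals $[s_i,s_{i+1})$ and at most one final, incomplete interval. An interval starting at $s_i$ has type $R$ if $R\le\langle V(s_i)\rangle<2R$. On it, $R/2\le\langle V\rangle\le3R$. Let $\xi_R=f_0(z)$ on the intervals of type $R$, and $\xi_R=0$ elsewhere.

Let $J_R$ be the integral against $f_0\,dz$ of the number of complete intervals of type $R$. Then $\Var\xi_R\le2J_R+m_R$. On each complete interval of type $R$, let $\xi^*$ be $f_0$ times the unit vector in the direction of $V(s_{i+1})-V(s_i)$. Let $\xi^*=0$ elsewhere. Then $\xi^*\in\cW(3R,m_R)$ and $\Var\xi^*\le2J_R$. By \eqref{B2},
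$$\tfrac12RJ_R\le\int E\cdot\rho[\xi^*]\,dtdx\lesssim R^d\cL+R^{(\epsilon+d-1)/2}\cE\big(J_R+\Psi(1)\big)^{1/2}.$$
Young's inequality gives \eqref{varR}.
\end{proof}

\begin{prop}\label{moments}
For $\psi\in C_c^1(\R^d)$ and $\epsilon>0$,
$$\|P_K\rho_\psi\|\le C\|\psi\|_{C^1}K^\epsilon\big(K^{-(1-\sigma)/3}+\cL^{1/4}K^{-1/4}\big).$$
The constant depends only on $d,T,\sigma,\epsilon$, the support of $\psi$, and upper bounds for $\cE$ and $\cL$.
\end{prop}

\begin{proof}
Let $\|\psi\|_{C^1}=1$ and take $m_R=1$. The moment $\rho_\psi$ is the sum of a bounded number of terms $\rho[\xi_R\psi(V)]$, and $\Var\xi_R\le C$ for each of them.

Apply Lemma \ref{stop} to $\xi_R$ with $G=E$ and $\delta=K^{-1/3}$. By \eqref{J} and \eqref{B2}, $J\le C\delta^{-1}(1+J)^{1/2}$, so that $J\le C\delta^{-2}$. Put $\bar V=v+\bar W$, so that $|V-\bar V|\le2\delta$. Replacing $\psi(V)$ by $\psi(\bar V)$ changes the density by $O(\delta)$ in $L^2$. Moreover
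$$\Var\big(\xi_R\psi(\bar V)\big)\le\Var\xi_R+\delta J\le CK^{1/3}.$$
The result follows from \eqref{B1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{avg} (i)]
Apply Proposition \ref{moments} with $E^\sharp=P_{\le n}E$ and $E^\flat=0$. As $n\to\infty$, these forces converge uniformly to $E$, with bounded Lipschitz constants. The flows converge, so the solutions converge weakly and the bound passes to the limit.
\end{proof}

\subsection*{\underline{Step 4}: Closing the estimate on the force field}

We return to the solutions $f_n$ of Section 2. Constants may now depend on $f_0$, but not on $n$.

\begin{prop}\label{close}
Let $\sigma\in[0,1/4)$ with $\sigma>\sigma_d(\beta)$. There are $c>0$ and a decomposition $E_n=E_n^\sharp+E_n^\flat$, of the kind required in Step 2, such that
\begin{equation}\label{unif}
\|P_KE_n^\sharp\|\lesssim K^{\sigma-c},\qquad\sup_{t\in I}\|P_KE_n^\flat(t)\|_{L^1}\lesssim K^{-c}.
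\end{equation}
If $d\le2$, then $E_n^\flat=0$.
\end{prop}

\begin{proof}
By Lemma \ref{energy}, there is $C_1$ such that $f=f_n/C_1$ satisfies $f\le1$ and $\int\langle v\rangle^2f\,dz\le1$. We apply Lemma \ref{shell} with $m_R=\min(1,4R^{-2})$. The weights $\xi_R$ depend only on $f$ and on the flow, and not on any decomposition of the force. Put $\rho_R=C_1\rho[\xi_R]$, so that
$$\rho_n=\sum_R\rho_R,\qquad\rho_R\ge0,\qquad\|\rho_R(t)\|_{L^1}\lesssim R^{-2}.$$
For any decomposition satisfying \eqref{force}, the bounds \eqref{B1} and \eqref{varR} give
\begin{multline}\label{rhoR}
\|P_K\rho_R\|\lesssim(KR)^\epsilon\Big(K^{-\frac12}R^{d-2}(1+\cE)+K^{-\frac{1-\sigma}3}R^{\frac{2(d-2)}3}\cE^{\frac13}\\
+K^{-\frac12}R^{d-1}\cL^{\frac12}+K^{-\frac14}R^{\frac{3d-4}4}\cL^{\frac14}\Big).
\end{multline}
We take $\cE=\sup_KK^{-\sigma}\|P_KE_n^\sharp\|$, which is finite for each $n$ with the choices below. We claim that, for some $c>0$,
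\begin{equation}\label{loop}
K^{-\sigma}\|P_KE_n^\sharp\|\lesssim K^{-c}(1+\cE).
\end{equation}

\begin{itemize}
\item \emph{The case $d\le2$.} Take $E_n^\sharp=E_n$ and $\cL=0$. By \eqref{mult}, the shells $R>K$ contribute $O(K^{\gamma-\sigma+d/2-2})$ to the left-hand side of \eqref{loop}. For $R\le K$ we use \eqref{rhoR}. Only its first line remains, and the powers of $R$ inside the bracket are non-positive. After multiplication by $K^{\gamma-\sigma}$, the exponents of $K$ are, up to $O(\epsilon)$,
$$\gamma-\sigma-\tfrac12\qquad\text{and}\qquad\tfrac23\big(\sigma_d(\beta)-\sigma\big).$$
All three exponents are negative, since $\gamma<1/2$ and $\sigma>\sigma_d(\beta)$.

\item \emph{The case $d\ge3$.} Let $r=\gamma/2+\epsilon$ and
$$E_n^\sharp=\sum_K\sum_{R\le K^r}\mathcal K_nP_K\rho_R,\qquad E_n^\flat=\sum_K\sum_{R>K^r}\mathcal K_nP_K\rho_R .$$
Both sums have finitely many non-zero terms. By \eqref{mult}, $\|P_KE_n^\flat(t)\|_{L^1}\lesssim K^{\gamma-2r}=K^{-2\epsilon}$, so we can take $\cL\lesssim1$. Multiply \eqref{rhoR} by $K^{\gamma-\sigma}$ and sum over $R\le K^r$. With $\sigma'=((d+1)\gamma-1)/2$, the four exponents of $K$ are, up to $O(\epsilon)$,
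$$\sigma'-\sigma-\tfrac\gamma2,\qquad\tfrac23(\sigma'-\sigma),\qquad\sigma'-\sigma,\qquad\sigma_d(\beta)-\sigma .$$
We have $\sigma_d(\beta)-\sigma'=(2-d\gamma)/8>0$, because $\gamma<4/(3d+4)$. So they are all negative.
\end{itemize}

Taking $\epsilon$ small proves \eqref{loop}. By \eqref{mult} and the conservation of mass, the left-hand side of \eqref{loop} is also $O(K^{\gamma+d/2})$. Using this for $K\le K_0$ and \eqref{loop} for $K>K_0$, we get
$$\cE\le CK_0^{\gamma+d/2}+CK_0^{-c}(1+\cE).$$
For a large $K_0$ this bounds $\cE$ independently of $n$. Then \eqref{loop} gives \eqref{unif}.
\end{proof}

\subsection*{\underline{Step 5}: The limit $n\to\infty$}

Fix $\sigma$ as in Proposition \ref{close}, and $s\in(\sigma,1/4)$. Let $\Phi\in C_c^\infty(I\times\R^{2d})$. By Propositions \ref{moments} and \ref{close},
\begin{equation}\label{mom}
\int f_n\Phi\,dv\quad\text{is bounded in }L^2(I;H^s)\cap L^\infty(I\times\R^d).
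\end{equation}
Indeed, this holds for products $\varphi(t,x)\psi(v)$, with a bound $C\|\varphi\|_{C^1}\|\psi\|_{C^1}$. A general $\Phi$ is a rapidly convergent sum of such products, by a Fourier expansion in $v$. Together with \eqref{unif}, this gives, for some $c>0$,
\begin{equation}\label{high}
\sup_n\int_I\Big|\int(1-P_{\le K})E_n\cdot\nabla_v\Phi\,f_n\,dz\Big|\,dt\le C_\Phi K^{-c}.
\end{equation}

For fixed $K$, the fields $P_{\le K}E_n$ are uniformly bounded. By \eqref{high}, the functions $t\mapsto\int f_n\Phi\,dz$ are therefore equicontinuous. After a diagonal extraction, $f_n(t)\rightharpoonup f(t)$ weakly-$*$ in $L^\infty$ for every $t\ge0$. The limit is weakly continuous, and $0\le f\le\|f_0\|_{L^\infty}$.

The measures $f_n(t)\,dz$ are tight. In $v$ this is Lemma \ref{energy}. In $x$ it follows from the continuity equation, whose current is bounded in $L^1$. Hence the mass of $f$ is conserved, and the Fourier transforms $\hat\rho_n(t,k)$ converge to $\hat\rho(t,k)$ pointwise and boundedly. Consequently $P_{\le K}E_n\to P_{\le K}E$ pointwise and boundedly, where $E$ is the force \eqref{VR} created by $f$.

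By Bernstein's inequality, each block $P_KE_n^\flat$ is bounded in $L^\infty$. Taking weak limits of the blocks in \eqref{unif} and summing them, we find $E\in L^2(I;H^{-\sigma})+L^1(I\times\R^d)$, with no $L^1$ part if $d\le2$. The bound \eqref{mom} also passes to the limit. These facts hold for every admissible $\sigma$.

In the weak formulation for $f_n$, split $E_n$ at frequency $K$. The low part converges:
$$\int P_{\le K}E_n\cdot\nabla_v\Phi\,f_n\,dtdz\longrightarrow\int P_{\le K}E\cdot\nabla_v\Phi\,f\,dtdz .$$
The high part is $O(K^{-c})$ by \eqref{high}. Letting $K\to\infty$ gives \eqref{weak}.

It remains to check the energy inequality. The kinetic energy is lower semicontinuous. If $\kappa=1$, so is the potential energy, by Fatou's lemma in the Fourier variable. If $d\le2$, the $\rho_n(t)$ are bounded in $L^2$ by Lemma \ref{energy}. The frequencies $|k|>K$ then contribute $O(K^{-\beta})$ to the potential energy, which therefore converges. In both cases $\mathcal H(f(t))\le\mathcal H(f_0)$. Theorem \ref{main} is proved. \qed

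\section{Concluding comments}

\subsection{The averaging exponent is optimal}

\begin{proof}[Proof of Theorem \ref{avg} (ii)]
We build a periodic array of lenses which refocuses the particles at regular times. First let $d=1$. For small $\ell>0$ put
$$\tau=C_2\ell^{(1+2\sigma)/3},\qquad\delta=\ell/\tau,$$
where $C_2$ is a large constant.

Take $\zeta\in C_c^\infty((0,1))$ with $\zeta\ge0$ and $\int\zeta(u)u^{-2}du=1$. On $[0,\tau]$ define
$$y(t)=t\big(1+2\delta\zeta(t/\ell)\big)^{-1/2},\qquad q=-y''/y,$$
and extend $q$ with period $\tau$. Then $|q|\lesssim\delta/\ell^2$, and $q$ is supported in the windows $(n\tau,n\tau+\ell)$, $n\in\mathbb N$. A second solution of $u''=-qu$ on $[0,\tau]$ is
$$\tilde y(t)=y(t)\Big(\frac1t-2\delta\int_0^t\frac{\zeta(t'/\ell)}{t'^2}\,dt'\Big).$$
It equals $1$ near $t=0$ and $1-2t/\tau$ for $t\ge\ell$. In the coordinates $(u,\tau u')$, the map over one period is thus $\left(\begin{smallmatrix}-1&1\\-2&1\end{smallmatrix}\right)$, whose square is $-\mathrm{Id}$. Also $|y|/\tau$, $|y'|$, $|\tilde y|$ and $\tau|\tilde y'|$ are bounded on $[0,\tau]$. So there is $c\in(0,1/16)$, independent of $\ell$, such that solutions with $|u(0)|\le c\ell$ and $|u'(0)|\le c\delta$ satisfy $|u|\le\ell/16$ and $|u'|\le\delta$ at all times.

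Let $S$ be smooth, odd and $1$-periodic, with $S(x)=x$ for $|x|\le1/4$. Let $\varphi\in C_c^\infty$ equal $1$ for $|x|\le T+2$. Set
$$E(t,x)=-q(t)\,\ell\,S(x/\ell)\,\varphi(x).$$
The function $S$ has mean zero, and the windows fill a fraction of the time comparable to $\delta$. Hence $\|E\|^2_{L^2H^{-\sigma}}\lesssim\ell^{2\sigma}\tau^{-2}\delta=C_2^{-3}$, which is at most $C_0^2$ for large $C_2$.

For integers $i,j$ with $|i\ell|\le1/2$ and $|j\delta|\le1/16$, and for $u$ as above, consider
$$X(t)=(i+nj)\ell+j\delta\,y(t-n\tau)+u(t),\qquad n\tau\le t\le(n+1)\tau .$$
This curve is $C^1$, with speed less than $1/2$ for small $\ell$. During the $n$-th window it stays within $\ell/8$ of $(i+nj)\ell$, where the force is linear. It is therefore an exact trajectory on $I$.

Let $f_0$ be the indicator function of the union of the boxes $|x-i\ell|\le c\ell$, $|v-j\delta|\le c\delta$. Its mass is at most $1$ and is bounded below independently of $\ell$. During each window, $\int\rho_\psi\,\varphi\cos(2\pi x/\ell)\,dx\gtrsim1$, and so $\|\rho_\psi(t)\|_{H^s}\gtrsim\ell^{-s}$. It follows that
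$$\|\rho_\psi\|^2_{L^2H^s}\gtrsim\delta\,\ell^{-2s}=C_2^{-1}\ell^{\,2(1-\sigma)/3-2s},$$
which is unbounded as $\ell\to0$.

If $d\ge2$, use the same force in the first direction, with $\varphi$ a cut-off in all space variables. Multiply $f_0$ by the indicator function of $\{|x'|\le1/4,\ |v'|\le1/4\}$, where $x'$ and $v'$ are the remaining variables.
\end{proof}

\subsection{Comments on the result}

The inequality $(1-\sigma)/3>\sigma$ holds exactly when $\sigma<1/4$. In dimensions one and two, Theorem \ref{main} therefore reaches the threshold $\beta=1/2$ predicted by the heuristic study. The example above uses an external force, however. It does not show that \eqref{VR} has no solutions for $\beta\le1/2$.

In dimension $d\ge3$, the further restriction on $\beta$ comes only from large velocities, through the positive powers of $R$ in \eqref{rhoR}. We do not claim that $\beta_d$ is optimal there.

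\subsection{Prospects}

It would be natural to try to reach $\beta>1/2$ in three dimensions. For $\beta\le1/2$ the product $Ef$ should no longer be defined by Sobolev duality, and one would probably have to use the antisymmetry of the interaction. We also leave open the uniqueness of our solutions and the exact conservation of their energy.

\end{document}
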